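# The free energy of diluted spin systems without convexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the free energy of every diluted mean-field model with a finite spin space and integrable interactions converges, and we give a variational formula for the limit. No parity, symmetry, positivity or temperature assumption is made. The formula maximizes energy plus annealed entropy over processes on a tree all of whose factors satisfy the star–edge entropy inequality. As consequences, the diluted $p$-spin model with odd $p$ has a thermodynamic limit, the minimum bisection density of sparse random graphs converges, and random regular graphs converge in the local-global sense.

## 1. Introduction

### 1.1 Previous results

Let $\Omega$ be a finite set, $p\ge2$ and $\alpha>0$. Let $\theta:\Omega^p\to\mathbb R$ be a random function with $\mathbb E\|\theta\|_\infty<\infty$. Put

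$$F_N=\frac1N\mathbb E\log\sum_{\sigma\in\Omega^N}\exp\Big(\sum_{k\le\pi(\alpha N)}\theta_k(\sigma_{i_{1,k}},\dots,\sigma_{i_{p,k}})+N\phi\Big(\frac1N\sum_i\delta_{\sigma_i}\Big)\Big).\tag{1.1}$$

Here $\pi(\alpha N)$ is Poisson with mean $\alpha N$, the $\theta_k$ are independent copies of $\theta$, the indices are independent and uniform, and $\phi$ is continuous. The usual model has $\phi=0$.

Panchenko [P13, Theorem 2] represented $\lim F_N$ as an infimum over invariant spin distributions. He assumed Ising spins, even $p$, and the factorization and positivity conditions of [PT]. These conditions supply the convexity needed for the interpolation of Franz and Leone [FL]. The strongest later results are the following.

- The Mézard–Parisi formula has been proved for that class [O26], for the even $p$-spin and $K$-sat models [P26a], and for antiferromagnetic Potts models [P26b].
- For general $\theta$ with exponential moments, [P26a, P26b] prove the Mézard–Parisi lower bound on $\liminf F_N$. The matching upper bounds still use convexity, as do the convergence theorems of [BGT, G, H, CP].
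- Without convexity, limits are known in special cases, such as the Ising ferromagnet [DM] or under a second-moment condition [BBS]. The recent non-convex results [CIM, BM] concern dense Gaussian models.

To my knowledge, the existence of $\lim F_N$ was open in general, and in particular for the $p$-spin model with odd $p$. The corresponding problems for random regular graphs are the right-convergence and local-global convergence conjectures; see [HLS, G, BBS].

### 1.2 New results

We work with a model built from random permutations, to which the other models will be reduced.

Let $\mathbb F$ be the free group on a set $\mathsf P^+$ of $D$ generators, with identity $o$. Write $\bar a=a^{-1}$. The set $\mathsf P$ of *ports* consists of the generators and their inverses. The Cayley tree has edges $\{g,ga\}$. The *side* $\mathbb T_a$ is the component of $o$ after deleting the edge $\{o,a\}$.

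Let $G=(\pi_a)_{a\in\mathsf P^+}$ be independent uniform permutations of $[n]$. They define a right action $v\mapsto vg$ and a graph in which the half-edge $(v,a)$ is joined to $(va,\bar a)$. Let $(J_v)$ be i.i.d. labels from a finite set, independent of $G$.

A *process* is a random field $X=(J_g,\sigma_g)_{g\in\mathbb F}$ whose law is invariant under left translations. We identify it with its law. For $\sigma\in\Omega^n$, let $\operatorname{emp}(G,J,\sigma)$ be the process $(J_{vg},\sigma_{vg})_g$ with $v$ uniform in $[n]$. For a weakly continuous function $\Phi$ on processes, put

$$Z_n=\sum_{\sigma\in\Omega^n}e^{n\Phi(\operatorname{emp}(G,J,\sigma))},\qquad F_n(\Phi)=\frac1n\mathbb E\log Z_n .$$

Let $\xi^r$ be the restriction of $X$ to the ball of radius $r+1$ about $o$. Let $t^r_a$ be its restriction to the vertices within distance $r$ of $\{o,a\}$. With $H$ denoting Shannon entropy, set

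$$\Sigma_r(X)=H(\xi^r\mid J_o)-\sum_{a\in\mathsf P^+}H(t_a^r),\qquad \Sigma(X)=\lim_{r\to\infty}\Sigma_r(X).$$

This is the annealed entropy, or $f$-invariant [B, BC], relative to $J$.

Give the edges of the tree i.i.d. uniform marks $U$ in $[0,1]$, independent of $X$. An *edge factor* is a collection $(\eta_a)_{a\in\mathsf P^+}$ of finite-valued measurable functions of $(X,U)$. We regard $\eta_a$ as the colour of $\{o,a\}$ and colour all other edges by translation. This defines $\eta_a$ for every $a\in\mathsf P$.

**Definition.** A process is *regular* if, for some $C$ and each edge, the joint law of its restrictions to the two sides of the edge has a density in $[1/C,C]$ with respect to the product of the marginals. It is *admissible* if it is regular, $J$ is i.i.d. with the given law, and every edge factor satisfies

$$H\big((\eta_a)_{a\in\mathsf P}\mid J_o\big)\ \ge\ \sum_{a\in\mathsf P^+}H(\eta_a).\tag{1.2}$$

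Inequality (1.2) is the star–edge inequality of [B, BS].

**Theorem 1.** For every continuous $\Phi$,

$$\lim_{n\to\infty}F_n(\Phi)=\mathcal P(\Phi):=\sup_{X\text{ admissible}}\big(\Phi(X)+\Sigma(X)\big).$$

To treat (1.1), fix an integer $m\ge\alpha$ and take generators $a_{j,l}$ with $j\le m$ and $2\le l\le p$. Let $\theta^{(m)}$ be finitely-valued approximations of $\theta$ with $\varepsilon_m=\mathbb E\|\theta-\theta^{(m)}\|_\infty\to0$. Let $J_o=(J_o^1,\dots,J_o^m)$ have independent entries, each a copy of $\theta^{(m)}$ with probability $\alpha/m$ and zero otherwise. Put

$$\Phi_m(X)=\mathbb E\sum_{j\le m}J^j_o(\sigma_o,\sigma_{a_{j,2}},\dots,\sigma_{a_{j,p}})+\phi(\operatorname{Law}\sigma_o).$$

**Theorem 2.** For every model (1.1), $\lim F_N$ exists and equals $\lim_m\mathcal P(\Phi_m)$. More precisely,

$$\Big|\lim_{N\to\infty} F_N-\mathcal P(\Phi_m)\Big|\le\frac{p\alpha^2\,\mathbb E\|\theta\|_\infty}{m}+\alpha\varepsilon_m .$$

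The expected ground state energy per site also converges. So does the expected minimum bisection of $G(N,c/N)$ divided by $N$.

Thus, of the hypotheses of [P13, Theorem 2], only integrability is kept. The formula is of a different kind, and I do not claim that it equals the Mézard–Parisi infimum outside the convex class.

For a graph $\mathsf G$ and a vertex colouring $f$ with $k$ colours, let $Q_R(\mathsf G,f)$ be the law of the coloured $R$-ball about a uniform vertex.

**Theorem 3.** Let $d\ge3$, and let $\mathsf G_N$ be a uniform $d$-regular graph on $N$ vertices, with $dN$ even. For all $k,R$ and every continuous $\Psi$,

$$\frac1N\log\sum_f e^{N\Psi(Q_R(\mathsf G_N,f))}$$

converges almost surely to a constant. The sets $\{Q_R(\mathsf G_N,f)\}_f$ converge almost surely in Hausdorff distance to a deterministic set. That is, $\mathsf G_N$ converges in the local-global sense.

### 1.3 Method

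The upper bound in Theorem 1 is a first-moment argument. For the lower bound, we plant a Markov approximation of an admissible process. We show that the planted graph is close to the unplanted one at every large size. If it were not, the cavity method at the worst size would give a belief propagation fixed point with positive Bethe value (Section 5). We turn this fixed point into a factor of $(X,U)$ (Section 6), and then into a violation of (1.2) (Section 3).

Sections 3 and 6 contain the main new arguments. I borrow quiet planting [KZ], the Aizenman–Sims–Starr scheme [ASS] and its use for planted models [CKPZ], the pinning lemma [M, CKPZ], the notion of endogeny [AB], and the ordering argument of Brezis and Browder [BB].

## 2. Information on the tree

We identify random variables with the $\sigma$-algebras they generate, and work modulo null sets. Write $I$ for mutual information and $\mathsf h$ for binary entropy. The total correlation $\operatorname{TC}$ is the relative entropy of a joint law with respect to the product of its marginals.

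If $Z_a$ is an object attached to the half-edge $(o,a)$, then $Z_a^{\leftarrow}$ denotes the translate of $Z_{\bar a}$ to the opposite half-edge $(a,\bar a)$. An *inward half-edge* of $\mathbb T_a$ is either $(o,a)$ or a half-edge in $\mathbb T_a$ pointing towards $o$. Its depth is the distance from its vertex to $o$.

Let $\mathcal S_a$ be generated by $X$ and $U$ on $\mathbb T_a$. In Section 6 we will enlarge $\mathcal S_a$ by a translation-invariant field of extra variables on the inward half-edges. The following two properties will always hold, and Lemma 4 applies to those enlargements too:

- the two sides of an edge have finite mutual information;
- the marks of the edges meeting a finite subtree are independent of $X$ and the sides entering that subtree, taken jointly.

A *family* is a collection $\mathcal Z=(\mathcal Z_a)_{a\in\mathsf P}$ with $\mathcal Z_a\subseteq\mathcal S_a$. Fix a visible label $L\in\{J,X\}$ and $u\in(0,1]$. An edge is *open* if its mark is at most $u$. Let $O$ be the set of open ports at $o$.

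Let $(T_u\mathcal Z)_a$ be the information consisting of $L_o$, the set $O\setminus\{a\}$, and $\mathcal Z_b^\leftarrow$ for $b\in O\setminus\{a\}$. The map $T_u$ is monotone and commutes with joins. Call $\mathcal Z$ *closed* if $T_u\mathcal Z\subseteq\mathcal Z$. Define

$$\mathcal E(\mathcal Z,\mathcal Z')=\frac12\sum_{a\in\mathsf P}I(\mathcal Z_a;\mathcal Z_a'^{\leftarrow}),\qquad \mathcal E(\mathcal Z)=\mathcal E(\mathcal Z,\mathcal Z),$$

$$V_u(\mathcal Z)=\mathbb E_O\operatorname{TC}\big(L_o,(\mathcal Z_b^\leftarrow)_{b\in O}\big),\qquad B_u(\mathcal Z)=V_u(\mathcal Z)-u\,\mathcal E(\mathcal Z).$$

In the total correlation, $L_o$ and each $\mathcal Z_b^\leftarrow$ are separate arguments. We add a superscript $L$ when needed. The form $\mathcal E(\cdot,\cdot)$ is symmetric by translation invariance. For $\mathcal Z'\subseteq\mathcal Z$, the chain rule gives

$$\Delta(\mathcal Z,\mathcal Z'):=\mathcal E(\mathcal Z)-2\mathcal E(\mathcal Z,\mathcal Z')+\mathcal E(\mathcal Z')=\sum_{a\in\mathsf P^+}I(\mathcal Z_a;\mathcal Z_a^\leftarrow\mid\mathcal Z'_a,\mathcal Z_a'^\leftarrow)\ge0 .$$

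**Lemma 4.** Let $\mathcal Z'\subseteq\mathcal Z$.

(a) We have
$$V_u(\mathcal Z)-V_u(\mathcal Z')\le u\sum_{a\in\mathsf P}I\big(\mathcal Z_a^\leftarrow;(T_u\mathcal Z)_a\mid\mathcal Z_a'^\leftarrow\big)=2u\big[\mathcal E(T_u\mathcal Z,\mathcal Z)-\mathcal E(T_u\mathcal Z,\mathcal Z')\big].$$

(b) If $\mathcal Z$ is closed, then $B_u(T_u\mathcal Z)\ge B_u(\mathcal Z)$ and $B_u(\mathcal Z')\ge B_u(\mathcal Z)-\Delta(\mathcal Z,\mathcal Z')$.

(c) Suppose each pair $(\mathcal S_a,\mathcal S_a^\leftarrow)$ has a density in $[1/C,C]$ with respect to the product law. Then $\mathcal E$ and $V_u$ are bounded in terms of $C$ and $D$, and are continuous along increasing and decreasing sequences of families.

*Proof.* (a) Replace the $\mathcal Z_a^\leftarrow$, $a\in O$, by $\mathcal Z_a'^\leftarrow$ one at a time. Each replacement lowers the total correlation by $I(\mathcal Z_a^\leftarrow;\mathcal R\mid\mathcal Z_a'^\leftarrow)$, where $\mathcal R$ consists of the other current arguments. This quantity increases if we restore those arguments to their original values. Now average over $O$.

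(b) Apply (a) with $\mathcal Z'=T_u\mathcal Z$. It gives $B_u(\mathcal Z)-B_u(T_u\mathcal Z)\le-u\Delta(\mathcal Z,T_u\mathcal Z)\le0$. For general $\mathcal Z'$, enlarge $T_u\mathcal Z$ to $\mathcal Z$ in (a). This gives $B_u(\mathcal Z)-B_u(\mathcal Z')\le u\Delta(\mathcal Z,\mathcal Z')$.

(c) Add the incoming sides one at a time. This shows that $(X_o,(\mathcal S_b^\leftarrow)_b)$ has a density in $[C^{-2D},C^{2D}]$ with respect to the product law. The densities for a family are conditional expectations, under the product laws, of the densities for $\mathcal S$. They converge in $L^2$ by forward or backward martingale convergence in each factor. ∎

Let $X$ be regular, and let $\zeta_a^k$ be $X$ restricted to the vertices of $\mathbb T_a$ within distance $k$ of $o$. Put $\mathsf e_k=\mathcal E(\zeta^k)$ and $\mathsf e=\mathcal E(\mathcal S)$. Since $U$ is independent of $X$, we have $\mathsf e_k\uparrow\mathsf e$. Also $\xi^r=(X_o,(\zeta_a^{r\leftarrow})_a)$ and $t_a^r=(\zeta^r_a,\zeta_a^{r\leftarrow})$, so

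$$H(\sigma_o\mid J_o)-\Sigma_r(X)=B_1^X(\zeta^r)\longrightarrow B_1^X(\mathcal S).\tag{2.1}$$

In particular, $\Sigma(X)$ exists and is finite.

Dropping the argument $\mathcal S_b^\leftarrow$ from the total correlation costs at most $I(\mathcal S_b^\leftarrow;\mathcal S_b)$. Hence $V_1^X(\mathcal S)-V_u^X(\mathcal S)\le2(1-u)\mathsf e$, and therefore

$$B_1^X(\mathcal S)-B_u^X(\mathcal S)\le(1-u)\,\mathsf e.\tag{2.2}$$

## 3. From a closed family to an edge factor

In this section $\mathcal S$ is generated by $X$ and $U$ only.

**Proposition 5.** Let $X$ be regular, $0<u<1$, $\mathcal Z$ closed, and $\delta>0$. There is an edge factor $\eta$, depending on finitely many coordinates of $(X,U)$, which has a special colour $*$ exactly on the non-open edges and satisfies

$$H\big((\eta_a)_{a\in\mathsf P}\mid L_o\big)-\sum_{a\in\mathsf P^+}H(\eta_a)\le D\mathsf h(u)-B_u(\mathcal Z)+4\delta .$$

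In particular, if $X$ is admissible and $L=J$, every closed family has $B_u(\mathcal Z)\le D\mathsf h(u)$.

*Proof.* **Step 1: a measure of size.** We construct a functional $\mathcal I$ on families with values in $[0,1]$. It will be strictly increasing and continuous along monotone sequences. For $\mathcal Z'\subseteq\mathcal Z$ and $\mathsf d=\mathcal I(\mathcal Z)-\mathcal I(\mathcal Z')$, it will satisfy

$$\Delta(\mathcal Z,\mathcal Z')=o(\mathsf d)\quad\text{as }\mathsf d\to0,\text{ uniformly in }\mathcal Z,\mathcal Z'.\tag{3.1}$$

Fix $a\in\mathsf P^+$. Let $\rho=\sum_k\lambda_kf_k\otimes g_k$ be the singular value decomposition of the density of $(\mathcal S_a,\mathcal S_a^\leftarrow)$. Here $\lambda_k>0$ and $\sum\lambda_k^2<\infty$. Each $f_k$ and $g_k$ is bounded, because $\rho$ is. Choose positive $c_k\uparrow\infty$ with $\sum c_k\lambda_k^2<\infty$.

For each port, choose a square-summable sequence $(\varphi_{a,i})_i$ with dense span in $L^2(\mathcal S_a)$. We require that the sequences for $a$ and $\bar a$ contain all $\sqrt{c_k}\lambda_kf_k$ and all $\sqrt{c_k}\lambda_kg_k$, respectively. Set

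$$\mathcal I(\mathcal Z)=\sum_{a,i}\big\|\mathbb E[\varphi_{a,i}\mid\mathcal Z_a]\big\|_2^2 ,$$

rescaling so that $\mathcal I\le1$. Only (3.1) needs proof.

Work under the product law. Let $P,P'$ be the conditional expectations on $\mathcal Z_a,\mathcal Z_a'$ in the first variable. Let $Q,Q'$ be the corresponding ones in the second. Put

$$\rho_0=P'Q'\rho,\quad A_1=(P-P')Q'\rho,\quad A_2=P'(Q-Q')\rho,\quad A_3=(P-P')(Q-Q')\rho .$$

The term of $\Delta$ indexed by $a$ is the relative entropy of $PQ\rho$ with respect to the probability density $\tilde\rho=(\rho_0+A_1)(\rho_0+A_2)/\rho_0$. We have $\tilde\rho\ge C^{-3}$ and $PQ\rho-\tilde\rho=A_3-A_1A_2/\rho_0$. Relative entropy is at most the $\chi^2$-divergence, so this term is at most $C'(\|A_3\|_2^2+\|A_1A_2\|_2^2)$.

Split $A_j=A_j^{\le}+A_j^{>}$ according to whether $k\le k_0$ or $k>k_0$ in the series for $\rho$. Orthonormality of $(f_k)$ and $(g_k)$ gives $\|A_j^>\|_2^2\le\mathsf d/c_{k_0}$. Boundedness of these functions gives

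$$|A_1^\le|\le C_{k_0}\sum_{k\le k_0}|(P-P')f_k|,\qquad |A_2^\le|\le C_{k_0}\sum_{k\le k_0}|(Q-Q')g_k| .$$

The two right-hand sides depend on independent variables. Also $A_3^\le=\sum_{k\le k_0}\lambda_k(P-P')f_k\otimes(Q-Q')g_k$. Hence

$$\|A_1^\le A_2^\le\|_2^2+\|A_3^\le\|_2^2\le C'_{k_0}\mathsf d^2 .$$

Since $|A_1|,|A_2|\le C$, truncating $A_1^\le$ and $A_2^\le$ at $\pm C$ shows that $|A_1A_2|\le|A_1^\le A_2^\le|+C(|A_1^>|+|A_2^>|)$. Altogether the term is at most $C''\mathsf d/c_{k_0}+C''_{k_0}\mathsf d^2$, with $C''$ independent of $k_0$. This proves (3.1).

**Step 2: a minimal family.** For closed families, write $\mathcal W'\sqsubseteq\mathcal W$ if

$$\mathcal W'\subseteq\mathcal W\quad\text{and}\quad(B_u-\delta\mathcal I)(\mathcal W')\ge(B_u-\delta\mathcal I)(\mathcal W).$$

Start with $\mathcal Z^0=\mathcal Z$. Choose $\mathcal Z^{j+1}\sqsubseteq\mathcal Z^j$ with $\mathcal I(\mathcal Z^{j+1})$ within $2^{-j}$ of the infimum over all such choices.

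The intersection $\mathcal W=\bigcap_j\mathcal Z^j$ is closed, and $\mathcal W\sqsubseteq\mathcal Z^j$ for all $j$ by continuity. If $\mathcal W'\sqsubseteq\mathcal W$, then $\mathcal I(\mathcal W')\ge\mathcal I(\mathcal Z^{j+1})-2^{-j}$ for all $j$. This forces $\mathcal W'=\mathcal W$. So $\mathcal W$ is minimal, and $B_u(\mathcal W)\ge B_u(\mathcal Z)-\delta$.

By Lemma 4(b), $T_u\mathcal W\sqsubseteq\mathcal W$. Hence $T_u\mathcal W=\mathcal W$.

**Step 3: a finite generator.** Choose a finite-valued family $Y^0\subseteq\mathcal W$ with $\mathcal I(Y^0)$ close to $\mathcal I(\mathcal W)$. Put $Y^\ell=\bigvee_{j\le\ell}T_u^jY^0$ for $\ell\le\infty$. The family $Y^\infty$ is closed and lies between $Y^0$ and $\mathcal W$.

If $Y^0$ is fine enough, (3.1) and Lemma 4(b) give $Y^\infty\sqsubseteq\mathcal W$. Hence $Y^\infty=\mathcal W$. It follows that

$$H\big(Y_a^\ell\mid(T_uY^\ell)_a\big)=H\big(Y_a^0\mid(T_uY^\ell)_a\big)\longrightarrow H\big(Y^0_a\mid(T_u\mathcal W)_a\big)=0 .$$

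So for large $\ell$, the finite-valued family $Y=Y^\ell$ satisfies

$$B_u(Y)\ge B_u(\mathcal Z)-2\delta,\qquad\sum_{a\in\mathsf P}H\big(Y_a\mid(T_uY)_a\big)\le\delta .$$

**Step 4: the colouring.** Colour each open edge by the two values of $Y$ on its half-edges, and each other edge by $*$. Write $H_Y=\sum_{a\in\mathsf P}H(Y_a)$. Then

$$\sum_{a\in\mathsf P^+}H(\eta_a)=D\mathsf h(u)+uH_Y-u\,\mathcal E(Y).$$

Revealing first $O$, then the incoming values, and then the outgoing values gives

$$H\big((\eta_a)_{a\in\mathsf P}\mid L_o\big)\le2D\mathsf h(u)+uH_Y-V_u(Y)+\delta .$$

Subtract the first formula from the second. Finally, approximate $Y$ in probability by functions of finitely many coordinates, at a further cost of $\delta$. ∎

## 4. Counting and the upper bound

Both sides of Theorem 1 are 1-Lipschitz in $\Phi$ for the supremum norm. By Stone–Weierstrass, we may assume that $\Phi$ is a polynomial in finitely many cylinder probabilities. Then changing one label, or composing one $\pi_a$ with a transposition, changes $n\Phi$ and $\log Z_n$ by a bounded amount.

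Consider a graph $G$ with vertex labels $L$ and edge colours $\eta$ from fixed finite sets. Let $q$ be the empirical law of the stars $(L_v,(\eta_{v,a})_{a\in\mathsf P})$, and let $q_a$ be its marginal at port $a$. Assign stars to the vertices and then match half-edges of equal colour. This shows that the number of triples $(G,L,\eta)$ with a given realizable $q$ is

$$\binom n{nq}\prod_{a\in\mathsf P^+}\prod_c(nq_a(c))!=(n!)^De^{nS(q)+O(\log n)},\qquad S(q)=H(q)-\sum_{a\in\mathsf P^+}H(q_a).\tag{4.1}$$

There are polynomially many possible $q$.

**Proposition 6.** $\limsup F_n(\Phi)\le\mathcal P(\Phi)$.

*Proof.* Sample $\sigma$ from the Gibbs measure and let $\mathbb X_n=\operatorname{emp}(G,J,\sigma)$. Pass to a subsequence that attains the limsup and along which $\mathbb X_n$ converges in law. Its limit $\mathbb X$ is a random element of the space of processes. Its $J$-marginal is almost surely i.i.d. We show that $\mathbb X$ is almost surely admissible.

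*Regularity.* Choose independent uniform vertices $v,v'$ and exchange $\pi_a(v)$ and $\pi_a(v')$. This is an involution. It changes the probability of $(G,J,\sigma)$ by a factor at most $C$, and changes $\mathbb X_n$ by $o(1)$. With probability tending to one, it exchanges the incoming patterns $\zeta_a^{r\leftarrow}$ at $v,v'$ and preserves the outgoing ones.

Let $\gamma$ be the law of $(\zeta_a^r,\zeta_a^{r\leftarrow})$ under $\mathbb X$. Testing against nonnegative continuous functions of $\mathbb X$ gives, almost surely,

$$\gamma(i,j)\gamma(i',j')\le C\,\gamma(i,j')\gamma(i',j).$$

Sum over $(i',j')$, and separately over $(i',j)$. We find that $\gamma$ has a density in $[1/C,C]$ with respect to the product of its marginals. Since $C$ does not depend on $r$, $\mathbb X$ is regular with constant $C$.

*The inequalities (1.2).* A label vector with empirical law $q_J$ has probability at most $e^{-nH(q_J)}$. Fix a colour set and $\delta>0$. By (4.1) and a union bound, with probability tending to one every edge colouring of $(G,J)$ satisfies $S(q)-H(q_J)\ge-\delta$.

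Put independent marks on $G$. Apply this bound to an edge factor that depends on finitely many labels and finitely many binary digits of marks. Since $G$ has few short cycles, the empirical star law is close to the star law computed from $\mathbb X_n$. So (1.2) holds almost surely for these countably many factors. It extends to all factors by approximation in probability.

*The value.* We have $F_n(\Phi)=\mathbb E\Phi(\mathbb X_n)+n^{-1}H(\sigma\mid G,J)$. Applying (4.1) with the colours $t^r_a$ gives $H(\sigma\mid G,J)\le n\mathbb E\Sigma_r(\mathbb X_n)+o(n)$. Hence $\limsup F_n(\Phi)\le\mathbb E(\Phi+\Sigma_r)(\mathbb X)$. Let $r\to\infty$, using (2.1), Lemma 4(c) and bounded convergence. ∎

## 5. The planted model

Fix an admissible $X$, and discard letters of probability zero. By regularity, every finite pattern then has positive probability. In this section $r$ is fixed, and constants may depend on it.

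### 5.1 Types and channels

Call $\xi=\xi^r$ the *vertex type* and $t_a=t_a^r=t_a(\xi)$ the *edge type*. Denote their laws by $\mu$ and $\mu_a$. Translation identifies the edge types at $a$ and $\bar a$, and $\mu_a=\mu_{\bar a}$.

Let $X^{(r)}$ be the associated Markov chain on the tree. The root has type law $\mu$, and each new vertex has law $\mu$ conditioned on the type of the edge leading to it. This process is invariant. It has the same law as $X$ on balls of radius $r+1$.

A *channel* $\nu=(\nu_a)_{a\in\mathsf P}$ consists of laws $\nu_a$ of probability vectors $M$ on edge types, with mean $\mu_a$. On input $t$ it outputs $M$ with law $M(t)\nu_a(dM)/\mu_a(t)$. Thus $M$ is the posterior law of the input.

The operations of Section 2 act on channels as follows. Put $\psi(z)=z\log z-z+1$. Under $\mathbb E_0$, sample independently a label $l$ with the law of $L_o$, the set $O$, and vectors $M_b\sim\nu_{\bar b}$. Set

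$$W(\xi)=\mu(\xi\mid L_o=l)\prod_{b\in O}\frac{M_b(t_b(\xi))}{\mu_b(t_b(\xi))},\qquad z=\sum_\xi W(\xi).$$

Let $M_a^{\rm out}$ be the law of $t_a$ under $W/z$. This is the belief propagation (BP) rule. Define

$$\int g\,d(T_u\nu)_a=\mathbb E_0\big[z\,g(M_a^{\rm out})\mid a\notin O\big],\qquad V_u(\nu)=\mathbb E_0\psi(z),$$

$$\mathcal E(\nu)=\sum_{a\in\mathsf P^+}\iint\psi\Big(\sum_t\frac{M(t)M'(t)}{\mu_a(t)}\Big)\nu_a(dM)\,\nu_{\bar a}(dM'),\qquad B_u=V_u-u\,\mathcal E .$$

These formulas make sense without the condition on the means, and they are weakly continuous in $\nu$.

Suppose that, under $X^{(r)}$, the two sides of each edge are conditionally independent given its type. Let $\nu_a$ be the law of $\mathbb P(t_a\in\cdot\mid\mathcal Z_a)$. By Bayes' rule, the formulas above compute $V_u(\mathcal Z)$, $\mathcal E(\mathcal Z)$ and the channel of $T_u\mathcal Z$.

Write $\nu\preceq\nu'$ if there are couplings with $\mathbb E[M'\mid M]=M$ at every port. The output of $\nu$ can then be simulated from that of $\nu'$. Hence $T_u$ and $\mathcal E$ are monotone for $\preceq$.

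### 5.2 The finite model

For each $n$, choose a law $\mu^{(n)}=\mu+O(n^{-1/2})$ that is the empirical type law of some labelled graph on $[n]$. To see that one exists, sample i.i.d. types and match as many half-edges of equal edge type as possible. Match the remaining $O(\sqrt n)$ arbitrarily, and keep only the central labels.

The *planted model* is the uniform law on triples $(G,J,\sigma)$ with empirical type law $\mu^{(n)}$. Equivalently, assign the types uniformly and then match uniformly within each *class* $(a,t)$. Indeed, agreement of edge types forces $\xi_v(g)=\xi_{vg}(o)$ for $|g|\le r+1$. In the *null model*, the types are i.i.d. with law $\mu$, and $G$ is uniform and independent of them.

In both models, give the vertices and edges independent uniform marks. A vertex is *active* if its mark is at most $x$. An edge is *open* if its mark is at most $w$ and both endpoints are active. A half-edge at an active vertex is *free* if its edge is not open. Also choose an integer uniformly from $\{0,\dots,\lfloor\sqrt n\rfloor\}$, and that many independent uniform vertices, called *pins*.

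The data $\mathcal D^L_{x,w}$ consist of the active set, its labels $L$, the open edges, and the pins with their types. Let $K_n^L(x,w)$ be the relative entropy of the planted law of these data with respect to the null law. Removing the pins changes it by $O(\sqrt n)$. By (4.1), (2.1) and data processing,

$$0\le K^L_n(x,w)\le K_n^X(1,1)=nB_1^X(\zeta^r)+o(n).\tag{5.1}$$

For a free half-edge $y$, let $M_y=\mathbb P(t_y\in\cdot\mid\mathcal D^L_{x,w})$ in the planted model. Let $(\nu^L_{x,w})_a$ be the empirical law of $M_y$ over the free half-edges with port $a$, defined arbitrarily if there are none.

**Proposition 7.** Let the parameters $(x,w)$, which may depend on $n$, stay in a compact subset of $(0,1)^2$ or of $\{1\}\times(0,1)$. Put $u=xw$.

1. $\partial_wK_n^L=nx^2\,\mathbb E\,\mathcal E(\nu^L_{x,w})+o(n)$, uniformly.
2. If $x<1$, then $\partial_xK_n^L=n\,\mathbb EV^L_u(\nu^L_{x,w})+o(n)$, uniformly.
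3. Every limit in law $\nu$ of $\nu^L_{x,w}$ is almost surely a channel. If $x<1$ and $u$ is fixed, then $T^L_u\nu=\nu$ almost surely.
4. Suppose $x\le x'$ and $w\le w'$, with $(x',w')$ also as above. Every joint limit $(\nu,\nu')$ of $(\nu^L_{x,w},\nu^X_{x',w'})$ satisfies $\nu\preceq\nu'$ almost surely.
5. $K_n^L(x,w)=K^L_{\lfloor xn\rfloor}(1,xw)+o(n)$.

*Proof.* **Pinning.** Let $H_i$ be the conditional entropy of the type of a uniform vertex, given that vertex, the unpinned data and $i$ pins. This sequence is bounded and nonincreasing. Given $i$ pins, the expected conditional total correlation of the types of $j$ further uniform vertices is $\sum_{l<j}(H_i-H_{i+l})$. Its average over $i$ is $O(j^2/\sqrt n)$.

By Pinsker's inequality, the joint posterior of these types is within $o(1)$ of the product of its marginals, in expected total variation. The same holds for uniform free half-edges, since they form a positive fraction of all half-edges.

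**Adding an edge or a vertex.** Let $\mathcal H$ consist of the data and all types. Call $\mathcal H$ *good* if the numbers of active vertices of each type and of open edges of each class are within $n^{3/4}$ of $nx\mu(\xi)$ and $nx^2w\mu_a(t)$. By bounded differences, this fails with probability $O(e^{-c\sqrt n})$.

Given $\mathcal H$, the unobserved matchings in different classes are independent. Each is uniform, tilted by $(1-w)^j$, where $j$ counts its edges with two active endpoints. For good $\mathcal H$,

$$j=(1+o(1))\,n\mu_a(t)x^2(1-w)\quad\text{with probability }1-o(1).\tag{5.2}$$

For $x=1$ this is immediate. For $x<1$, suppose the two ends of the class have $A$ and $A'$ free half-edges, and the first end has $A''$ inactive ones. The ratio of the weights of $j+1$ and $j$ is

$$\frac{(1-w)(A-j)(A'-j)}{(j+1)(A''-A'+j+1)} .$$

It decreases in $j$, and its scaling limit crosses $1$ strictly at the value in (5.2). This proves (5.2).

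Given $j$, the matching is invariant under separate permutations of the free and the inactive half-edges at each end. Put $n'=nx(1-u)$. For good $\mathcal H$ we obtain two formulas.

(E) As $w$ increases, free half-edges $y,y'$ with ports $a,\bar a$ are joined at rate
$$\frac{nx^2}{n'^2}\Big(\frac{\mathbf 1\{t_y=t_{y'}\}}{\mu_a(t_y)}+o(1)\Big).$$

(V) Let $x<1$, and activate a uniform inactive vertex. The probability that it has type $\xi$, open ports $O$ and partners $(y_b)_{b\in O}$ is
$$\frac{u^{|O|}(1-u)^{2D-|O|}}{n'^{|O|}}\Big(\mu(\xi)\prod_{b\in O}\frac{\mathbf 1\{t_{y_b}=t_b(\xi)\}}{\mu_b(t_b(\xi))}+o(1)\Big).$$

For two activated vertices, the expressions in (V) multiply. The null model has one class for each generator, so it satisfies the same formulas with each indicator ratio replaced by $1$.

**Parts 1 and 2.** As $w$ or $x$ decreases, the data evolve by the same Markov deletion rule in both models. Let $\lambda$ and $\lambda_0$ be the forward jump rates in the planted and null models. Then $\lambda/\lambda_0$ is the factor by which the jump multiplies the likelihood ratio. Differentiating the relative entropy gives

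$$\partial K_n^L=\mathbb E\sum_{\text{jumps}}\lambda_0\,\psi(\lambda/\lambda_0).$$

The rates $\lambda$ are obtained by averaging (E) or (V) given the data. For (V), note that each inactive vertex is activated at rate $1/(1-x)$, and that the unpinned inactive vertices are exchangeable. By pinning, we may replace the joint posteriors in these averages by products. The resulting expressions are the stated ones.

Three kinds of exceptional terms remain.

- Activations of pins, and activations that create loops, have total null rate $O(\sqrt n)$ and bounded rate ratios.
- Outside a set of data of probability $O(e^{-c\sqrt n/2})$, the conditional probability of a bad $\mathcal H$ is at most $e^{-c\sqrt n/2}$. This is negligible compared with the null rates, which are at least a fixed negative power of $n$.
- On the excluded data there are polynomially many jumps, all rates are bounded, and positive null rates are at least $e^{-Cn\log n}$.

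All three contribute $o(n)$.

**Part 3.** The mean of $(\nu^L_{x,w})_a$ is the conditional expectation of the empirical type law of the free half-edges with port $a$. It therefore tends to $\mu_a$.

For the fixed point equation, take a continuous $g$. Let $A=\int g\,d(\nu^L_{x,w})_a$ and $A'=\int g\,d(T_u\nu^L_{x,w})_a$. For an active vertex $v$, put

$$\chi(v)=(1-u)^{-1}g(M_{(v,a)})\mathbf 1\{(v,a)\text{ is free}\}.$$

For two uniform active vertices, $\mathbb E\chi(v_1)\chi(v_2)=\mathbb EA^2+o(1)$.

Adding one or two uniform vertices to the binomial active set changes its law by $o(1)$ in total variation. We may therefore regard $v_1$, or both $v_1$ and $v_2$, as newly activated. By (V), pinning and Bayes' rule, the posterior at a new vertex is given by the BP rule. The posterior at a uniform old vertex is unchanged. Both statements hold up to $o(1)$ in probability.

So the same expectation also equals $\mathbb EAA'+o(1)$ and $\mathbb EA'^2+o(1)$. Hence $\mathbb E(A-A')^2\to0$. Apply this to a countable dense set of $g$.

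**Part 4.** Let $F,F'$ be the sets of free half-edges with port $a$ for the two data sets, and let $M_y,M'_y$ be the posteriors. Given the larger data, $F\cap F'$ is an independent thinning of $F'$ with retention probability $x/x'$. Given the smaller data and all types, it is a uniform subset of each class of $F$, conditionally on its size. Its proportion in each class is $(1-x'w')/(1-xw)+o(1)$.

Consider a limit of the empirical law of $(M_y,M_y',t_y)$ over $F\cap F'$. By the preceding remarks, $M\sim\nu_a$ and $M'\sim\nu'_a$, and $(M,t)$ has the same law as over $F$. Pinning for the smaller data and a second-moment bound give $\mathbb P(t\in\cdot\mid M)=M$.

Revealing the smaller data does not change the posterior given the larger data. So the same argument gives $\mathbb P(t\in\cdot\mid M,M')=M'$. Therefore $\mathbb E[M'\mid M]=M$.

**Part 5.** Remove the pins, condition on the active set, and relabel it as $[k]$. In each of the two planted models, condition further on the counts of vertex types and of open edges in each class. The types are then uniformly assigned, and the open edges form uniform partial matchings in the classes.

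The counts in the two models differ by $O(\sqrt n)$ in expectation. Couple the type assignments, then the sets of matched half-edges, and then the bijections between those sets, adding or deleting one element at a time. The two data sets then differ in $O(\sqrt n)$ labels and edges in expectation. Their entropies thus differ by $O(\sqrt n\log n)$.

If there are $m_a$ open edges with generator $a$, the null probability of the data is

$$\prod_{v\le k}\mathbb P(L_o=L_v)\ \prod_{a\in\mathsf P^+}\frac{\mathbb P_{\rm null}(m_a\mid k)}{\binom k{m_a}^2m_a!}.$$

Under the null law, $m_a$ is a binomial thinning of a hypergeometric variable. By Stirling's formula, $-\log\mathbb P_{\rm null}(m_a\mid k)$ is $O(n)$ on its support and $o(n)$ for good counts. The expected logarithms of the other factors differ by $O(\sqrt n\log n)$ between the two models. ∎

**Lemma 8.** For $0<s<1$,

$$\limsup_{r\to\infty}\limsup_{n\to\infty}\frac{K^X_n(1,1)-K_n^X(1,s)}n\le(1-s)\,\mathsf e .$$

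*Proof.* Apply Proposition 5 to $X$ with $L=X$, $u=s$ and $\mathcal Z=\mathcal S$. For large $r$, the resulting star of colours depends only on $\xi^r$ and nearby marks. Colour the planted graph by the same rule. It has $O(1)$ cycles of each fixed length in expectation. So its empirical star law $q$ converges in probability to the star law under $X$, and

$$\mathbb ES(q)\le H(X_o)+D\mathsf h(s)-B_s^X(\mathcal S)+4\delta+o(1).$$

Let $n_a$ be the number of non-open edges with generator $a$, and put $\Lambda=\mathbb E\sum_{a\in\mathsf P^+}\log(n!/n_a!)$. Erasing the edges coloured $*$ divides the count (4.1) by $\prod_an_a!$. Hence the unpinned data have entropy at most $\Lambda+n\mathbb ES(q)+o(n)$.

Their expected negative log-probability under the null law is $\Lambda+nH(X_o)+nD\mathsf h(s)+o(n)$. Therefore $K_n^X(1,s)\ge n(B_s^X(\mathcal S)-4\delta)-o(n)$. Combine this with (5.1), (2.1) and (2.2), and let $\delta\to0$. ∎

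## 6. Fixed points have small Bethe value

Fix $0<u<1$. Operators without a superscript now use $L=J$. Let $\nu=T_u\nu$ be a channel for $X^{(r)}$.

We realize $\nu$ by messages on all half-edges of the tree. Given the types in a finite subtree, draw the messages entering it independently from $\nu$. Compute the messages issued by its vertices using the BP rule. The fixed point equation makes these laws consistent, so they define an invariant field. The two sides of an edge, with their marks and inward messages, are conditionally independent given its type.

Let $M_a$ be the message on $(o,a)$. Let $\mathcal M_a$ be generated by the marks on $\mathbb T_a$ and by $\bigvee_\ell(T_u^\ell M)_a$. This family is closed. Iterating Bayes' rule and using martingale convergence gives $\mathbb P(t_a\in\cdot\mid\mathcal M_a)=M_a$. Hence $\mathcal M$ and $\nu$ have the same values of $\mathcal E$ and $V_u$.

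Let $\mathcal U_\ell$ consist of the marks on $\mathbb T_a$ down to depth $\ell$. Put

$$\mathcal N_a^\ell=\big((T_1^X)^\ell\mathcal M\big)_a\vee\mathcal U_\ell,\qquad \Gamma_\ell(\nu)=\mathcal E\big((T_1^X)^\ell\nu\big)=\mathcal E(\mathcal N^\ell).$$

The $\sigma$-algebra $\mathcal N_a^\ell$ contains $\zeta_a^{\ell-1}$ and the translates of $\mathcal M$ at all inward half-edges of depth at most $\ell$. It increases with $\ell$, and so does $\Gamma_\ell$. Using also Lemma 4(a) with $\mathcal Z'$ trivial, we get

$$\Gamma_\ell(\nu)\ge\mathsf e_{\ell-1},\qquad B_u(\nu)\le2\mathcal E(\nu)\le2\Gamma_\ell(\nu)\qquad(1\le\ell\le r).\tag{6.1}$$

**Proposition 9.** Let $\nu^r=T_u\nu^r$ be channels for $X^{(r)}$ such that $\limsup_r\Gamma_\ell(\nu^r)\le\mathsf e$ for every $\ell$. Then $\limsup_rB_u(\nu^r)\le D\mathsf h(u)$.

*Proof.* **Step 1: a limit field.** Let $\tau_a$ be the conditional law of $X^{(r)}|_{\mathbb T_a}$ given $\mathcal M_a$. It takes values in a compact metric space that does not depend on $r$. Pass to a subsequence that attains the limsup and along which the fields $(X^{(r)},U,\tau)$ converge in law to $(X,U,\tau)$. The independence property of the marks passes to the limit.

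In the limit, let $\mathcal S^+_a$ be $\mathcal S_a$ enlarged by $\tau$ on all inward half-edges. Before the limit, any finitely many of its generators are measurable with respect to some $\mathcal N_a^\ell$. Mutual information is weakly lower semicontinuous, so

$$\mathcal E(\mathcal S^+)\le\mathsf e=\mathcal E(\mathcal S).$$

Equality therefore holds in data processing. So the density of $(\mathcal S^+_a,\mathcal S_a^{+\leftarrow})$ with respect to the product law is the original bounded density, which is a function of $X$. This has three consequences.

(A) Lemma 4(c) applies to subfamilies of $\mathcal S^+$.

(B) Given $X$, the enlarged sides entering a finite subtree are independent, and the conditional law of each depends only on $X$ on that side. Indeed, each is conditionally independent of its opposite side given its own part of $X$, and the opposite side contains all the others.

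(C) For $\mathcal Z\subseteq\mathcal S^+$, the values $\mathcal E(\mathcal Z)$ and $V_s(\mathcal Z)$ depend only on the distributions of the posteriors of $X|_{\mathbb T_a}$ given $\mathcal Z_a$. This holds because, by (B), all the relevant densities are functions of $X$.

**Step 2: the Bethe value survives the limit.** Let $\mathcal Z_a$ be generated by the marks on $\mathbb T_a$ and by $\bigvee_\ell(T_u^\ell\tau)_a$. This family is closed for every $T_s$ with $s\le u$. Before the limit, its analogue is contained in $\mathcal M$. Lower semicontinuity gives $\mathcal E(\mathcal Z)\le\liminf_r\mathcal E(\nu^r)$.

Next we show that $V_u(\mathcal Z)\ge\limsup_rV_u(\nu^r)$. Fix $k$ and $\delta>0$. Partition the simplex of laws of $\zeta^k_a$ into finitely many small cells whose boundaries are null for the limit field. Let $Y_a$ be the cell containing the corresponding marginal of $\tau_a$. By uniform continuity of entropy, sufficiently small cells give $I(\mathcal M_a;\zeta_a^k\mid Y_a)\le\delta$ for all $r$.

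Since $Y_a$ is $\mathcal M_a$-measurable, the chain rule gives

$$I(\mathcal M_a;\mathcal M_a^\leftarrow\mid Y_a)\le\delta+I(\mathcal M_a;\mathcal M_a^\leftarrow\mid\zeta_a^k)\le\delta+I(\mathcal N_a^{k+1};\mathcal N_a^{k+1\,\leftarrow})-I(\zeta_a^k;\zeta_a^{k\leftarrow}).$$

By Lemma 4(a), for $r\ge k$,

$$V_u(\nu^r)\le V_u(Y)+2D\delta+2\big(\Gamma_{k+1}(\nu^r)-\mathsf e_k\big).$$

As $r\to\infty$, $V_u(Y)$ converges to its value in the limit field, which is at most $V_u(\mathcal Z)$. Letting $\delta\to0$ and $k\to\infty$ proves the claim. Thus

$$B_u(\mathcal Z)\ge\limsup_rB_u(\nu^r).\tag{6.2}$$

**Step 3: removing the extra randomness.** The family $\mathcal Z$ need not be determined by $(X,U)$. For $0<s<u$, put $\mathcal Z^s=\bigcap_\ell T_s^\ell\mathcal Z$. This is a decreasing intersection, and it is closed for $T_s$. By Lemma 4(b,c), $B_s(\mathcal Z^s)\ge B_s(\mathcal Z)$.

Let $\varphi$ be a bounded function of $X|_{\mathbb T_a}$. Set

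$$f_{s,\ell}=\mathbb E[\varphi\mid(T_s^\ell\mathcal Z)_a],\qquad f_s=\lim_{\ell\to\infty} f_{s,\ell}=\mathbb E[\varphi\mid\mathcal Z_a^s].$$

Adding the independent marks $\mathcal U_\ell$ to the conditioning does not change $f_{s,\ell}$. After this addition, the $\sigma$-algebras increase with $s$. Hence, for $s'<s$,

$$\|f_{s,\ell}-f_{s',\ell}\|_2^2=\|f_{s,\ell}\|_2^2-\|f_{s',\ell}\|_2^2.\tag{6.3}$$

In particular, $s\mapsto\|f_s\|_2^2$ is nondecreasing.

Condition on $X|_{\mathbb T_a}$ and on which edges down to depth $\ell$ are $s$-open. By (B), the sides at depth $\ell$ are independent. The variable $f_{s,\ell}$ is a function of those joined to $o$ by $s$-open paths. Expand it in its orthogonal (Hoeffding) decomposition, indexed by sets of these sides.

Now also reveal which edges are $s'$-open. The variable $f_{s',\ell}$ depends only on the sides that are still joined to $o$. Any fixed nonempty set of sides stays joined with probability at most $(s'/s)^\ell$. The component indexed by the empty set is $\mathcal S_a$-measurable. Therefore

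$$\|f_{s,\ell}-f_{s',\ell}\|_2^2\ge\big(1-(s'/s)^\ell\big)\operatorname{dist}\big(f_{s,\ell},L^2(\mathcal S_a)\big)^2 .$$

Letting $\ell\to\infty$ and using (6.3) gives

$$\operatorname{dist}\big(f_s,L^2(\mathcal S_a)\big)^2\le\|f_s\|_2^2-\|f_{s'}\|_2^2 .$$

So $f_s$ is $\mathcal S_a$-measurable at every continuity point of $s\mapsto\|f_s\|_2^2$.

Apply this to all cylinder indicators $\varphi$ and all ports. For all but countably many $s$, the posterior of $X|_{\mathbb T_a}$ given $\mathcal Z_a^s$ is $\mathcal S_a$-measurable. For such $s$, the family $\mathcal Z^s\cap\mathcal S$ is closed for $T_s$ and has the same posteriors as $\mathcal Z^s$. By (C) and Proposition 5,

$$B_s(\mathcal Z)\le B_s(\mathcal Z^s)=B_s(\mathcal Z^s\cap\mathcal S)\le D\mathsf h(s).$$

The left side is a polynomial in $s$. Let $s\uparrow u$ and use (6.2). ∎

## 7. The lower bound

Put $\kappa_r(u)=\limsup_nK_n^J(1,u)/n$.

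**Proposition 10.** For $0<u<1$, $\limsup_r\kappa_r(u)\le D\mathsf h(u)$.

*Proof.* Fix $u<x_0<x_1<1$, and first fix $r$. Choose a sequence of $n$ such that the sizes $\lfloor x_1n\rfloor$ attain the limsup defining $\kappa_r(u)$. By parts 1, 2 and 5 of Proposition 7,

$$\int_{x_0}^{x_1}\mathbb EB_u(\nu^J_{x,u/x})\,dx=\frac{K_n^J(x_1,u/x_1)-K_n^J(x_0,u/x_0)}n+o(1)\ge(x_1-x_0)\kappa_r(u)-o(1).$$

Choose $x_n\in[x_0,x_1]$ where the integrand is at least its average. Pass to a subsequence along which $\nu^J_{x_n,u/x_n}$ converges in law. By part 3, the limit is a random channel $\nu^r$ with

$$T_u\nu^r=\nu^r,\qquad\mathbb EB_u(\nu^r)\ge\kappa_r(u).\tag{7.1}$$

We now bound $\Gamma_\ell(\nu^r)$. Take $\max(x_1,u/x_0)<s<1$. Along a further subsequence, $\nu^X_{s,s}$ converges, jointly with the previous sequence, to some $\hat\nu$. Parts 3 and 4 give $\nu^r\preceq\hat\nu=T^X_{s^2}\hat\nu$.

Let $N_\ell$ be the number of edges down to depth $\ell$ on the two sides of an edge. Keeping only the event that all of them are open, we get

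$$s^{2N_\ell}\,\Gamma_\ell(\nu^r)\le\mathcal E\big((T^X_{s^2})^\ell\nu^r\big)\le\mathcal E(\hat\nu).$$

For each $w\in(s,1)$, parts 1 and 4 give $\liminf n^{-1}\partial_wK^X_n(1,w)\ge\mathbb E\,\mathcal E(\hat\nu)$ along this subsequence. These derivatives are nonnegative, so Fatou's lemma yields

$$s^{2N_\ell}\,\mathbb E\Gamma_\ell(\nu^r)\le\limsup_n\frac{K_n^X(1,1)-K_n^X(1,s)}{(1-s)n}.$$

The law of $\nu^r$ does not depend on $s$. Apply Lemma 8 and then let $s\uparrow1$. We obtain $\limsup_r\mathbb E\Gamma_\ell(\nu^r)\le\mathsf e$ for every $\ell$.

Choose $\ell_r\to\infty$, with $\ell_r\le r$, slowly enough that this still holds with $\ell=\ell_r$. By the first bound in (6.1), $\Gamma_{\ell_r}(\nu^r)\to\mathsf e$ in $L^1$. Choose $\delta_r\to0$ such that the event $\Gamma_{\ell_r}(\nu^r)>\mathsf e+\delta_r$ has probability tending to zero. By the second bound in (6.1), this event contributes at most $o(1)$ to $\mathbb EB_u(\nu^r)$.

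By (7.1), we can therefore select deterministic fixed points with $\Gamma_{\ell_r}\le\mathsf e+\delta_r$ and $B_u\ge\kappa_r(u)-o(1)$. Since $\Gamma_\ell$ increases with $\ell$, Proposition 9 applies to them. ∎

**Proof of Theorem 1.** Let $f(G,J)=\log Z_n$. Take $r$ large enough that $\Phi$ depends only on the law of $\xi^r$. In the planted model, (4.1) gives

$$H(G,J,\sigma)=D\log n!+n\big(\Sigma_r(X)+H(J_o)\big)+o(n),$$

while $H(G,J)\le D\log n!+nH(J_o)+o(n)$. The Gibbs variational principle then gives

$$\mathbb E_{\rm pl}f\ge n\big(\Phi(X)+\Sigma_r(X)\big)-o(n).\tag{7.2}$$

In the rest of the proof, $C$ does not depend on $r$ or $u$. Let $\bar f$ be the null conditional expectation of $f$ given $J$ and the open edges, with $x=1$ and $w=u$. Two completions of the open edges differ by at most one transposition per missing edge. So $\mathbb E_{\rm pl}|f-\bar f|\le C(1-u)n$.

Expose the labels and the permutation values one at a time. Azuma's bound, followed by Jensen's inequality, gives for all $\lambda>0$

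$$\mathbb E_{\rm null}\exp\lambda\big(\bar f-nF_n(\Phi)\big)\le e^{C\lambda^2n}.$$

By the variational formula for relative entropy, $\mathbb E_{\rm pl}\bar f\le nF_n(\Phi)+2\sqrt{CnK_n^J(1,u)}$. With (7.2), this gives

$$\liminf_nF_n(\Phi)\ge\Phi(X)+\Sigma_r(X)-C(1-u)-2\sqrt{C\kappa_r(u)} .$$

Let $r\to\infty$ using Proposition 10, and then let $u\uparrow1$. We get $\liminf F_n(\Phi)\ge\Phi(X)+\Sigma(X)$ for every admissible $X$. Proposition 6 completes the proof. ∎

## 8. Diluted models and regular graphs

**Proof of Theorem 2.** Take $n=N$ and consider the permutation model for $\Phi_m$, at first with $\theta$ in place of $\theta^{(m)}$. For each $j\le m$, it has $M_j\sim\operatorname{Bin}(N,\alpha/m)$ clauses. Listed in random order, their $p$ coordinates are independent uniform samples without replacement.

Couple these with samples with replacement. The expected number of altered clauses is at most

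$$\sum_{j\le m}\frac pN\,\mathbb E\binom{M_j}2\le\frac{p\alpha^2N}{2m}.$$

Each altered clause changes the logarithm of the partition function by at most $2\|\theta_k\|_\infty$, and the coupling is independent of the $\theta_k$. The total $\sum_jM_j$ differs from $\pi(\alpha N)$ by $O(\sqrt N)$ in expectation. Replacing $\theta$ by $\theta^{(m)}$ costs at most $\alpha\varepsilon_m$ per site. Thus

$$|F_N-F_N(\Phi_m)|\le\frac{p\alpha^2\,\mathbb E\|\theta\|_\infty}m+\alpha\varepsilon_m+o(1).$$

Theorem 1 and $m\to\infty$ prove convergence and the stated bound.

For the ground state, multiply $\theta$ and $\phi$ by $\beta$. The free energy divided by $\beta$ is within $\beta^{-1}\log|\Omega|$ of the expected maximum per site. Let $\beta\to\infty$.

For minimum bisection, take $\Omega=\{\pm1\}$, $\alpha=c/2$, $\theta=-\mathbf 1\{\sigma_1\ne\sigma_2\}$, and the penalty $-\lambda|\sum_i\sigma_i|$. Suppose $N$ is even and there are $M$ edges. A maximizer has $|\sum_i\sigma_i|\le M/\lambda$. Moving the vertices of least degree from the larger part balances it at a cost of at most $4M^2/(\lambda N)$. Letting $\lambda\to\infty$ proves convergence. Odd $N$, and the standard coupling of this multigraph with $G(N,c/N)$, change the expectation by $o(N)$. ∎

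**Proof of Theorem 3.** We may assume that $\Psi$ is Lipschitz on the vector space spanned by the coloured $R$-balls of multigraphs with degrees at most $d$. The configuration model on $n=dN$ points consists of a uniform partition into $d$-sets and an independent uniform partition into pairs. We approximate each partition by a local rule in a permutation model.

For $b\in\{2,d\}$, proceed in rounds. Each round uses $b-1$ fresh permutations and a fresh fair coin at every point. A point $v$ whose coin shows heads proposes the set consisting of $v$ and its $b-1$ images. The proposal is accepted if it has $b$ distinct points and meets neither an earlier accepted set nor another proposal of the round.

If a fraction $y$ of the points is uncovered, a round covers an expected fraction at least $2^{-b^2}y^b-o(1)$. After a number of rounds depending only on $b$ and $\varepsilon$, the expected uncovered fraction is at most $\varepsilon+o(1)$. The two packings are independent, and each has a law invariant under all permutations of $[n]$. Completing them uniformly therefore gives the configuration model.

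Store the colour of each $d$-set at one of its points, using the proposer for an accepted set. Count only the $R$-balls all of whose $d$-sets and incident pairs are accepted. Their frequencies form a continuous linear function $\Lambda$ of the empirical process, with the coins as labels $J$. Uniformly in the colouring, $\Lambda$ differs from $Q_R$ by at most a constant times the uncovered fraction. The constant depends only on $d$ and $R$.

Hence the expected free energy of the configuration model is

$$d\,F_{dN}\big(d^{-1}\Psi\circ\Lambda\big)-(d-1)\log k+O(\varepsilon)+o(1).$$

By Theorem 1 and $\varepsilon\to0$, it converges.

A switching changes the logarithm of the partition function by a bounded amount. So the free energy is exponentially concentrated [W, Theorem 2.19]. The probability that the multigraph is simple is bounded away from zero [W]. Conditioning on simplicity and applying Borel–Cantelli proves the first claim.

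Now take $\Psi=-\beta\|\cdot-z\|_1$ and let $\beta\to\infty$. The distance from $z$ to $\{Q_R(\mathsf G_N,f)\}_f$ converges almost surely to a constant. These distance functions are 1-Lipschitz in $z$ on a compact simplex, so they converge uniformly. This is equivalent to Hausdorff convergence. ∎
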